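\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{ass}{Assumption}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\sa}{\mathfrak{s}}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Noise-Induced Instability]{Noise-Induced Instability in Infinite Dimensions\\ \large An Adiabatic Formula for Transverse Lyapunov Exponents}
\author{Claude}
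\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the transverse Lyapunov exponent of a Gaussian laminar state of a stochastic PDE in the limit of strong noise or small viscosity. Under a controllability condition, it is asymptotic to the average of the growth rates of the frozen inviscid problems. One Brownian motion is enough, and no invariant cone is needed. For the untruncated Rayleigh--B\'enard equations, with noise of strength $\sigma$ on the temperature mode that becomes the $Z$ variable of the Lorenz system, the exponent is asymptotic to $\Gamma(3/4)\sqrt{\Pra\,\sigma/\pi}$. Strong noise therefore makes the conductive state nonlinearly unstable at every positive Rayleigh number. We also show that arbitrarily weak noise destabilizes a no-slip channel flow at high Reynolds number, and we find the exact asymptotics for stochastic Kolmogorov flow. The main tool is an inequality for entire functions on Wiener space, which bounds the typical value from below by the value at a single control path.
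\end{abstract}

\maketitle

\section{Introduction}

Many randomly forced systems have a closed set of states $\mcM_0$ that the noise cannot leave, and one wants to know whether nearby trajectories are drawn to it. For Markov processes on locally compact spaces, F\"oldes and Stacy \cite{FS24} proved that they are (extinction) if the Lyapunov exponents transverse to $\mcM_0$ are negative. Bena\"im \cite{Ben18} had proved that they are not (persistence) if these exponents are positive. What remains, in any given model, is to find the sign.

In fluid mechanics $\mcM_0$ consists of the laminar states, and the question is whether noise that preserves them can nevertheless make them unstable. The fluid model treated in \cite{FS24} is the three-dimensional Lorenz system. We study the question for the following partial differential equations.

\textit{Rayleigh--B\'enard convection} with horizontally uniform random heating, where $\mcM_0$ consists of the motionless conductive states. The Lorenz system is a three-mode truncation of this model.

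\textit{Channel flow} between no-slip walls with a random streamwise force, where $\mcM_0$ consists of the parallel flows.

\textit{Kolmogorov flow} on the torus, where $\mcM_0$ is spanned by the forced mode.

In each case, after separating Fourier sectors and rescaling, the linearization about $\mcM_0$ has the form
\begin{equation}\label{eq:lin}
v'=-Av+\alpha B(z(t))v+C_\alpha v .
\end{equation}
Here $A$ is the dissipation, $z$ is an Ornstein--Uhlenbeck process describing the laminar state, $B(z)$ is the inviscid linearization, $C_\alpha$ is bounded, and $\alpha$ is large. Our main result, Theorem \ref{main}, says that the top Lyapunov exponent satisfies
\begin{equation}\label{eq:formula}
\lim_{\alpha\to\infty}\frac{\lambda(\alpha)}{\alpha}=\E\big[\max\Re\operatorname{spec}B(z(0))\big].
\end{equation}

\subsection{The Adiabatic Formula}
For the Lorenz system, \eqref{eq:formula} is due to Coti Zelati and Hairer \cite{CZH21}. Positivity of the exponent for the Lorenz 96 system was proved in \cite{BBPS25}. Hairer and Stacy \cite{HS26} then proved \eqref{eq:formula} for matrices of any size under an irreducibility condition, and applied it to Galerkin truncations of the Navier--Stokes equations. As they point out, their viscosity threshold may depend on the truncation.

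In infinite dimensions the perturbation can move to high frequencies, where it is damped at an unbounded rate. The works \cite{HR,HPRY} control this effect and give finite lower bounds for the exponent. The persistence theory of \cite{FS26} is aimed at equations with nonnegative solutions. For randomly heated convection, \cite{FGRW} gives sufficient conditions for stability by the energy method.

The closest result is that of Liu, Liu and Shi \cite{LLS26}. For the Navier--Stokes equations on the torus, forced on one Fourier shell of radius greater than one, they show that the transverse exponent lies between two positive multiples of $\nu^{-1/2}$. They also construct a second invariant measure. Their proof uses a combination of energy and enstrophy which confines the perturbation to a cone around finitely many modes, and which is special to that forcing. They ask whether the rescaled exponent converges \cite[Remark 1.2]{LLS26}. We know of no earlier proof of \eqref{eq:formula} for a fluid PDE.

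\subsection{Our Method}
The upper bound in \eqref{eq:formula} follows from subadditivity. For the lower bound, we must show that the norms of the solution operators on two consecutive time blocks almost multiply. As in the work of Ledrappier and Young \cite{LY91}, we use the randomness between the blocks to prevent cancellation. As in \cite{LLS26}, this randomness is an Ornstein--Uhlenbeck bridge. The difficulty is that the two vectors to be connected can have frequency of order $\sqrt\alpha$, while the noise may couple only neighboring modes. An expansion of fixed order does not connect them.

We use instead that the solution operator is an entire function of the noise path. Theorem \ref{gauss} bounds the expected logarithm of such a function from below by its value at any one sufficiently regular path. This lets us replace the noise by an exact control, and in particular switch it off. We steer both vectors to the lowest mode and isolate that mode by the moment method \cite{FR71}. The logarithmic cost is subquadratic in the frequency, whereas the dissipation is quadratic. Hence the cost can be absorbed in the energy identity, and no a priori bound on the frequency is needed.

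Lower bounds on Lyapunov exponents by subharmonicity go back to Herman \cite{Her83}, and dimension-free estimates for analytic functions on balls appear in \cite{NSV03}. We have not found Theorem \ref{gauss} in the literature.

\subsection{Discussion of our Examples}

\subsubsection{Rayleigh--B\'enard Convection}
We put noise of strength $\sigma$ on the same mode as in \cite{CZH21,FS24}, but keep the full Boussinesq equations. Theorem \ref{benard} gives
$$\lambda(\sigma)\sim\Gamma(3/4)\sqrt{\Pra\,\sigma/\pi}.$$
Below the deterministic onset of convection, the conductive state is thus globally attracting for weak noise and almost surely nonlinearly unstable for strong noise.

\subsubsection{Channel Flow}
Theorem \ref{channel} identifies the inviscid limit of the exponent with the mean growth rate of Rayleigh's equation. The limit is positive even when the mean flow has no inviscid instability and the noise is arbitrarily weak.

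\subsubsection{Kolmogorov Flow}
Theorem \ref{kolm} answers the question of \cite{LLS26} when one real mode is forced, and gives the value of the limit.

\medskip
In the first two examples we prove linear and nonlinear instability, but we do \emph{not} construct a second invariant probability measure. High horizontal wave numbers remain stable, so the existing persistence criteria do not apply, and this question stays open.

\subsection{Organization of Paper}
Sections \ref{sec:not} and \ref{sec:res} contain the assumptions and the two general theorems. Section \ref{sec:facts} collects facts from potential theory and spectral theory. We prove the Gaussian inequality in Section \ref{sec:gauss} and the adiabatic formula in Section \ref{sec:proof}. Section \ref{sec:classes} gives two tools for applications, and Section \ref{sec:ex} treats the examples.

\section{Notation and Assumptions}\label{sec:not}

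Let $\HH$ be a separable, infinite-dimensional complex Hilbert space, and let $A\ge0$ be self-adjoint with compact resolvent. We write $P_\Lambda$ for its spectral projection on $[0,\Lambda]$, and $N(v)=\|A^{1/2}v\|^2$. For bounded $T$, set $\Re T=(T+T^*)/2$ and $\Im T=(T-T^*)/2i$. We write $\sa(T)$ for the logarithm of the spectral radius of $e^T$. For all generators below, this is the largest real part of the spectrum. Constants $C$ may change from line to line and do not depend on $\alpha$.

\subsection{The Linear Equation}
Let $B_0,\dots,B_d$ be bounded operators, and let $C_\alpha$ be bounded uniformly in $\alpha\ge1$. For $z\in\C^d$ put
$$B(z)=B_0+\sum_{i=1}^dz_iB_i,\qquad L_\alpha(z)=-A+\alpha B(z)+C_\alpha,\qquad L_\alpha=L_\alpha(0),$$
and set $\sa(z)=\sa(B(z))$ and $\sa_\alpha(z)=\sa(L_\alpha(z))/\alpha$.

For $h\in L^1((0,\tau);\C^d)$, let $J^h$ be the solution operator of $v'=L_\alpha(h(t))v$ from time $0$ to time $\tau$. The Dyson series shows that $J^h$ is compact, that it is an entire function of $h$, and that
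\begin{equation}\label{eq:dyson}
\|J^h\|\le1+\|J^h-e^{-\tau A}\|\le\exp\Big(C\alpha\int_0^\tau(1+|h|)\,dt\Big).
\end{equation}
The operator $(J^h)^*$ solves the adjoint equation, which has the same form.

Let $z(t)$, $t\in\R$, be the stationary solution of
$$dz_i=-\gamma_i(z_i-\bar z_i)\,dt+\sigma_i\,dW_i,\qquad\gamma_i,\sigma_i>0,$$
with independent Brownian motions $W_i$, and let $\mu$ be the law of $z(0)$. We write $J_{s,t}$ for the solution operator of \eqref{eq:lin} from $s$ to $t$, and $F_\alpha(t)=\E\log\|J_{0,t}\|$. By Kingman's theorem, almost surely
\begin{equation}\label{eq:king}
\lambda(\alpha):=\lim_{t\to\infty}\frac1t\log\|J_{0,t}\|=\lim_{t\to\infty}\frac{F_\alpha(t)}t=\inf_{t>0}\frac{F_\alpha(t)}t\in[-\infty,\infty).
\end{equation}

\subsection{Assumptions}

\begin{ass}\label{as1}
The operators $\Re B_i$ are compact, and one of the following holds:
\begin{enumerate}[label=(\alph*)]
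\item $\sa(z)>0$ for $\mu$-a.e.\ $z$;
\item $B_0=C_\alpha=0$, each $\Re B_i$ is Hilbert--Schmidt, and $\sa(z)=\sa(-z)$ on $\R^d$.
\end{enumerate}
\end{ass}

For real $z$ the essential spectrum of $B(z)$ then lies on the imaginary axis, so $\sa(z)\ge0$.

Some irreducibility is needed for \eqref{eq:formula}: for a direct sum, the limit is a maximum of averages rather than the average of a maximum. A \emph{control of duration $\tau$} is a function $h\in H^1_0((0,\tau);\C^d)$ with $\|h'\|_{L^2}\le1$.

\begin{ass}\label{as2}
There are $c\in(0,\frac12]$, $C>0$ and $\omega\in\C$ such that, for all large $\alpha$, there are unit vectors $e,e^*$ with $L_\alpha e=\omega e$ and the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every $\eta\in(0,1]$ there is $q\in L^1(\eta,2\eta)$ with $\|q\|_{L^1}\le\exp(C\eta^{-2})$ and
$$\int q(t)e^{tL_\alpha}\,dt=\ip{\cdot}{e^*}e.$$
\item For every $\Lambda\ge\alpha$ and $v\in\HH$ there are controls $h_1,h_2$ of duration at most $\Lambda^{-c}$ such that
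$$\min\big(|\ip{J^{h_1}v}{e^*}|,|\ip{J^{h_2}e}{v}|\big)\ge\exp(-C\Lambda^{1-c})\|P_\Lambda v\|.$$
\end{enumerate}
\end{ass}

\section{Main Results}\label{sec:res}

\begin{thm}\label{main}
Under Assumptions \ref{as1} and \ref{as2}, $\lambda(\alpha)$ is finite for large $\alpha$, and
$$\lim_{\alpha\to\infty}\frac{\lambda(\alpha)}\alpha=\int\sa(z)\,\mu(dz).$$
\end{thm}

The proof rests on the following inequality, which does not refer to \eqref{eq:lin}.

\begin{thm}\label{gauss}
Let $(e_k)$ be an orthonormal sequence in a complex Hilbert space $E$. Let $Y=\sum_k\rho_kg_ke_k$, where the $g_k$ are independent real standard Gaussians and $0<\rho_k\le\rho/k$. Let $f$ be an entire map from $E$ to a complex Banach space such that, for some $M\in\R$ and $\beta>0$,
$$\log\|f(y)\|\le M+\beta\|y\|\qquad\text{for all }y\in E.$$
Then for every $h=\sum_k\rho_kh_ke_k$ with $h_k\in\C$ and $H^2:=\sum_k|h_k|^2<\infty$,
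$$\E\log\|f(Y)\|\ge M-C\log(2+H)\Big(M-\log\|f(h)\|+\beta(\rho+2\|h\|)\Big),$$
where $C$ is an absolute constant.
\end{thm}

\begin{rem}\label{rem:ou}
We apply this with $E=L^2((0,t);\C^d)$, where $Y$ is the centered part of $z$ conditioned on $z(0)$, or on $z(0)$ and $z(t)$. The admissible $h$ are the $H^1$ paths that vanish at the conditioned times, and $H$ is the Cameron--Martin norm:
$$H^2=\sum_i\sigma_i^{-2}\int_0^t|h_i'+\gamma_ih_i|^2\ge\sum_i\sigma_i^{-2}\int_0^t|h_i'|^2.$$
By the min-max principle, the Karhunen--Lo\`eve coefficients of $Y$ are at most those of $(\sigma_iW_i)$. So we may take $\rho=Ct$.
\end{rem}

\section{General Facts}\label{sec:facts}

\subsection{Subharmonic Functions and Exponential Sums}
The next two lemmas are classical. We include proofs to record how the constants behave.

\begin{lem}\label{pot}
Let $O\subset\C$ be bounded, open and convex, let $I\subset O$ be a compact real interval, and let $\mathcal K\subset O$ be compact. If $u\le m$ is subharmonic on $O$, $\varphi$ is a probability density on $I$, and $p\in\mathcal K$, then
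$$\int_I(m-u)\varphi\le C\log(2+\|\varphi\|_\infty)\,(m-u(p)),$$
where $C$ depends only on $O$, $I$ and $\mathcal K$.
\end{lem}

\begin{proof}
Assume $u(p)>-\infty$. By the Riesz decomposition \cite{Ran95}, $m-u$ is a nonnegative harmonic function plus a positive mixture of Green functions $G(\cdot,y)$. Fix a compact convex neighborhood $O'\subset O$ of $I\cup\mathcal K$. Harnack's inequality gives the claim for the harmonic part and for $G(\cdot,y)$ with $y\notin O'$. If $y\in O'$, then $G(p,y)\ge1/C$ and $G(x,y)\le C+\log^+(1/|x-y|)$. The integral of the last expression against $\varphi$ is at most $C\log(2+\|\varphi\|_\infty)$.
\end{proof}

\begin{lem}\label{muntz}
Let $\kappa_j\ge j^2/C$ for $j\ge1$, and suppose $\kappa_n\ne\kappa_j$ for all $j\ne n$. For each $\eta\in(0,1]$ there is $q\in L^1(\eta,2\eta)$ with $\int q(t)e^{-\kappa_jt}dt=\delta_{jn}$ and
$$\|q\|_{L^1}\le\exp(2\eta\kappa_n+C\eta^{-2})\prod_{j\ne n}|1-\kappa_n/\kappa_j|^{-1}.$$
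\end{lem}

\begin{proof}
Let $\Phi(x)=\prod_{j\ne n}(1-x/\kappa_j)=\sum_m\Phi_mx^m$. Comparison with the product formula for $\sinh$ gives $|\Phi_m|\le C^m/(2m)!$. Take a Gevrey function $\chi\ge0$ supported in $(\eta,2\eta)$, with $\int\chi=1$ and $\|\chi^{(m)}\|_{L^1}\le(C/\eta)^m(m!)^{3/2}$. Then $\tilde q=\sum_m\Phi_m\chi^{(m)}$ satisfies
$$\|\tilde q\|_{L^1}\le\sum_m(C/\eta)^m(m!)^{-1/2}\le e^{C\eta^{-2}},\qquad\int\tilde qe^{-\kappa t}dt=\Phi(\kappa)\int\chi e^{-\kappa t}dt.$$
Divide $\tilde q$ by the value of the last expression at $\kappa=\kappa_n$.
\end{proof}

\subsection{The Frozen Spectrum}
The convergence of unstable eigenvalues in (ii) below is known in related settings, see \cite{SF08}.

\begin{lem}\label{visc}
Let $T$ be bounded, let $\tau$ be the maximum of the essential spectrum of $\Re T$, and put $T_\alpha=T+(C_\alpha-A)/\alpha$.
\begin{enumerate}[label=(\roman*)]
\item If $b>\max(\tau,\sa(T))$, then $\|e^{tT_\alpha}\|\le C_be^{bt}$ for all $t\ge0$ and all large $\alpha$.
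\item If $\sa(T)>\tau$, then $\sa(T_\alpha)\to\sa(T)$.
\item If $\Im T$ is Hilbert--Schmidt and $C_\alpha=0$, then $\liminf_\alpha\sa(T_\alpha)\ge\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\tau'>\tau$ the operator $K=(\Re T-\tau')_+$ has finite rank. The semigroups generated by $T_\alpha-K$ are bounded by $e^{(\tau'+C/\alpha)t}$. By the Trotter--Kato theorem they converge strongly to $e^{t(T-K)}$, and the same holds for the adjoints. Hence every term of positive order in the Dyson series in $K$ converges in norm. For fixed $t$ this gives
\begin{equation}\label{eq:close}
\limsup_{\alpha\to\infty}\|e^{tT_\alpha}-e^{tT}\|\le2e^{\tau't}.
\end{equation}
For (i), take $\tau'<b$, choose $t$ with $\|e^{tT}\|+2e^{\tau't}<e^{bt}$, and iterate.

For (ii), the spectrum of $T$ in $\{\Re>\tau'\}$ is discrete. Take $\tau'<b<\sa(T)$ such that the line $\{\Re=b\}$ contains no spectrum. Splitting $\HH$ along this line shows that the resolvent of $e^{tT}$ is at most $Ce^{-bt}$ on the circle of radius $e^{bt}$, for all large $t$. Fix $t$ large. By \eqref{eq:close}, for large $\alpha$ the circle lies in the resolvent set of every convex combination of $e^{tT}$ and $e^{tT_\alpha}$. The spectral projection for its exterior therefore stays nonzero, so $\sa(T_\alpha)>b$. Now let $b\uparrow\sa(T)$ and use (i).

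For (iii), write the matrix $T^\Lambda=P_\Lambda T_\alpha P_\Lambda$ in Schur form as a diagonal matrix plus a strictly triangular matrix $U$. Then $\|\Re U\|_{HS}=\|\Im U\|_{HS}\le\|\Im T\|_{HS}$. By Weyl's inequality, the $p$-th largest eigenvalue of $\Re T^\Lambda$ is at most $\sa(T^\Lambda)+\|\Im T\|_{HS}/\sqrt p$. Given $p$ and $\epsilon$, the min-max principle shows that this eigenvalue exceeds $\tau-\epsilon$ for all large $\alpha$ and $\Lambda$. By the Dyson series, $e^{T^\Lambda}P_\Lambda\to e^{T_\alpha}$ in norm as $\Lambda\to\infty$. Since the spectral radius is upper semicontinuous, $\sa(T_\alpha)\ge\tau-\epsilon-\|\Im T\|_{HS}/\sqrt p$.
\end{proof}

\begin{lem}\label{frozen}
Under Assumptions \ref{as1} and \ref{as2}, the functions $\sa_\alpha$ are bounded in $L^2(\mu)$ for large $\alpha$, and they converge to $\sa$ in $\mu$-measure.
\end{lem}

\begin{proof}
By Vesentini's theorem on the spectral radius \cite{Ran95}, $\zeta\mapsto\sa_\alpha(\zeta z)$ is subharmonic. It is at most $C(1+|\zeta z|)$, and $\sa_\alpha(0)\ge-|\omega|$. Let $|z|=1$ and $R\ge1$. After rescaling by $R$, Lemma \ref{pot} bounds the average of $|\sa_\alpha(rz)|$ over any set $S\subset[0,R]$ by $CR\log(2+R/|S|)$. Applying this to superlevel sets gives $\int_0^R\sa_\alpha(rz)^2dr\le CR^3$. The $L^2(\mu)$ bound follows in polar coordinates.

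If $z$ is real and $\sa(z)>0$, then $\sa_\alpha(z)\to\sa(z)$ by Lemma \ref{visc}(ii). This settles case (a).

In case (b), fix a real $z$ with $\sa(z)=0$. The spectrum of $B(z)$ is then purely imaginary. Let $\tau_*=\sa(-iB(z))$. This number is at least the maximum of the essential spectrum of $\Im B(z)$. Consider the subharmonic functions
$$w_\alpha(\zeta)=\sa_\alpha(\zeta z)+\tau_*\Im\zeta.$$
Lemma \ref{visc}(i) gives $\limsup_\alpha w_\alpha\le0$ on $\{\Im\zeta\le0\}$. Parts (ii) and (iii) then give $w_\alpha(-i)\to0$. Let $\varpi$ be harmonic measure at $-i$ for the half-disc $\{|\zeta|<3,\ \Im\zeta<0\}$. Then $\int w_\alpha\,d\varpi\ge w_\alpha(-i)$, and $\int w_\alpha^+d\varpi\to0$ by dominated convergence. Hence $\int|w_\alpha|\,d\varpi\to0$.

We conclude that for every real $z$, $\sa_\alpha(rz)\to\sa(rz)$ in measure for $r\in[1,2]$. The image of $\mu(dz)\,dr$ under $(z,r)\mapsto rz$ is equivalent to $\mu$, which proves the claim.
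\end{proof}

\section{Entire Functions on Wiener Space}\label{sec:gauss}

In this section we prove Theorem \ref{gauss}. For a rotation-invariant complex Gaussian, the inequality is a consequence of the sub-mean value property. We pass from a complex Gaussian to $Y$ along a random holomorphic curve.

\begin{proof}
Assume $f(h)\neq0$. Put $X(y)=M+\beta\|y\|-\log\|f(y)\|\ge0$ and
$$K=\log(2+H)\big(X(h)+\beta(\rho+\|h\|)\big).$$
It suffices to show $\E X(Y)\le CK$. If $y:O\to E$ is holomorphic and $\|y\|\le\Theta$, Lemma \ref{pot} gives
\begin{equation}\label{eq:disc}
\int_IX(y(\zeta))\varphi(\zeta)\,d\zeta\le C\log(2+\|\varphi\|_\infty)\big(X(y(p))+\beta\Theta\big).
\end{equation}
Let $Y'=\sum_k\rho_kg_k'e_k$ be an independent copy of $Y$.

\emph{Step 1: a bound in probability suffices.} Apply \eqref{eq:disc} to $y(\zeta)=Y\cos\zeta+Y'\sin\zeta$, with $\varphi$ uniform on $[0,\pi/2]$ and $p\in\{0,\pi/2\}$. For real $\zeta$, the vector $y(\zeta)$ has the law of $Y$. By concavity of $x\mapsto x\wedge T$, there is an absolute constant $C_1\ge1$ such that for all $t,T>0$,
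\begin{align*}
\E[X(Y)\wedge T]&\le C_1\E[X(Y)\wedge X(Y')\wedge T]+C\beta\rho\\
&\le C_1t+C_1\Prb(X(Y)>t)\,\E[X(Y)\wedge T]+C\beta\rho.
\end{align*}
Set $\epsilon=1/(10C_1)$. Letting $T\to\infty$, we see that it suffices to prove $\Prb(X(Y)>CK)\le5\epsilon$.

\emph{Step 2: a complex Gaussian.} Let $a_k=\log(Qk^{1/3})$, where the absolute constant $Q\ge2$ is chosen in Step 3. Put
$$G=\sum_k\rho_k\cosh(a_k)(g_k+ig_k')e_k.$$
Then $\E\|G\|\le C\rho$, and $e^{i\theta}G$ has the law of $G$ for every real $\theta$. The sub-mean value property gives $\E\log\|f(h+G)\|\ge\log\|f(h)\|$. Hence $\E X(h+G)\le X(h)+C\beta\rho$.

Apply \eqref{eq:disc} to $y(\zeta)=\zeta h+G$ on $\{|\zeta|<2\}$, with $p=1$ and $\varphi$ uniform on $[0,\epsilon/(1+H)]$. Taking expectations, we find a deterministic $\zeta$ in this interval with $\E X(\zeta h+G)\le CK$. The relative entropy of the law of $\zeta h+G$ with respect to that of $G$ is at most $\zeta^2H^2/2\le\epsilon^2/2$. The inequalities of Pinsker and Markov now give $\Prb(X(G)>CK)\le2\epsilon$.

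\emph{Step 3: return to the real Gaussian.} Put
$$Y(\zeta)=\sum_k\rho_k\big(g_k\cos(a_k\zeta)+g_k'\sin(a_k\zeta)\big)e_k.$$
Since $\sum_kk^{-2}k^{5/6}<\infty$, this series is almost surely holomorphic on $\{|\Im\zeta|<5/4\}$. Its supremum $\Theta$ there satisfies $\E\Theta\le C\rho$. For real $\zeta$, the vector $Y(\zeta)$ has the law of $Y$.

The vector $Y(i)$ is obtained from $G$ by replacing $g_k'$ with $g_k'\tanh a_k$. The relative entropy of the two laws is therefore at most
$$C\sum_k(1-\tanh a_k)^2\le CQ^{-4}\sum_kk^{-4/3},$$
with $C$ independent of $Q$. Choose $Q$ so that their total variation distance is at most $\epsilon$. Then $X(Y(i))+\beta\Theta\le CK$ with probability at least $1-4\epsilon$. On this event, \eqref{eq:disc} with $p=i$ gives $\int_0^1X(Y(\zeta))\,d\zeta\le CK$. So $X(Y(\zeta))\le CK/\epsilon$ outside a set of $\zeta\in[0,1]$ of measure at most $\epsilon$. By Fubini's theorem, $\Prb(X(Y)>CK/\epsilon)\le5\epsilon$.
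\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

Throughout this section Assumptions \ref{as1} and \ref{as2} hold and $\alpha$ is large.

\subsection{Short Blocks}

\begin{lem}\label{block}
For each $t>0$ we have $|F_\alpha(t)|\le C_t\alpha$. Moreover,
$$\lim_{t\downarrow0}\limsup_{\alpha\to\infty}\Big|\frac{F_\alpha(t)}{\alpha t}-\int\sa\,d\mu\Big|=0.$$
\end{lem}

\begin{proof}
Let $t\le1$. Condition on $z(0)=a$ and write $z=m+Y$ on $[0,t]$, where $m$ is the conditional mean. Put
$$f(y)=J^{m+y},\qquad h=a-m,\qquad\psi_{\alpha,t}(a)=\frac{\E\log\|f(Y)\|}{\alpha t}.$$
Then $f(h)=e^{tL_\alpha(a)}$, so $\log\|f(h)\|\ge\alpha t\,\sa_\alpha(a)$. With $R=2+|a|$, we have $H\le CR$ and $\rho+\|h\|\le CtR$.

By \eqref{eq:dyson}, Theorem \ref{gauss} applies with $M=C\alpha tR$ and $\beta=C\alpha\sqrt t$. It gives
$$|\psi_{\alpha,t}(a)|\le C\log R\,\big(R+|\sa_\alpha(a)|\big).$$
By Lemma \ref{frozen}, the functions $\psi_{\alpha,t}$ are uniformly integrable. The same argument works for $t>1$, with constants depending on $t$. This proves the first claim.

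Now fix $a$ and $\epsilon>0$. Lemma \ref{visc}(i) and Gronwall's inequality give, for large $\alpha$,
$$\log\|f(y)\|\le C_{a,\epsilon}+\alpha t(\sa(a)+\epsilon)+C_{a,\epsilon}\alpha\sqrt t\,\|y-h\|.$$
This bounds $\psi_{\alpha,t}$ from above. Using it in Theorem \ref{gauss} for the lower bound, we get
$$|\psi_{\alpha,t}(a)-\sa(a)|\le C\log R\,\Big(\epsilon+|\sa_\alpha(a)-\sa(a)|+C_{a,\epsilon}\Big(\sqrt t+\frac1{\alpha t}\Big)\Big).$$
By Lemma \ref{frozen}, $\psi_{\alpha,t}\to\sa$ in $\mu$-measure as first $\alpha\to\infty$ and then $t\to0$. Uniform integrability gives the second claim.
\end{proof}

\subsection{Bounding the Frequency}
Fix $C_0$ such that $\E[\alpha\|B(z(0))\|+\|C_\alpha\|]\le C_0\alpha$, and put
$$D(t)=C_0\alpha t-F_\alpha(t),\qquad D(0)=0.$$
For each nonzero compact operator $J$, choose unit vectors $\xi(J)$ and $v(J)$, Borel measurable in $J$, with $J\xi(J)=\|J\|v(J)$. Then also $J^*v(J)=\|J\|\xi(J)$. Set
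$$n(t)=\E N(v(J_{0,t})),\qquad n^*(t)=\E N(\xi(J_{0,t})).$$

\begin{lem}\label{freq}
The function $D$ is nondecreasing. Both $\int_0^Tn(t)\,dt$ and $\int_0^Tn^*(t)\,dt$ are at most $D(T)$.
\end{lem}

\begin{proof}
By the energy inequality, the function
$$g(t)=\int_0^t\big(\alpha\|B(z(s))\|+\|C_\alpha\|\big)ds-\log\|J_{0,t}\|$$
is nondecreasing. Let $t>0$ be a point where it is differentiable, and put $w(s)=J_{0,s}\xi(J_{0,t})$. For $s>0$ this solution is continuous with values in the domain of $A^{1/2}$, so $\|w\|^2$ is $C^1$. The function $\log\|J_{0,s}\|-\log\|w(s)\|$ has a minimum at $s=t$. Its derivative therefore vanishes there, and the energy identity for $w$ gives $g'(t)\ge N(v(J_{0,t}))$. Since $\int_0^Tg'\le g(T)$, the bound for $n$ follows by taking expectations.

For $n^*$, apply the same argument to $t\mapsto J_{-t,0}^*$, and use that $J_{-t,0}$ and $J_{0,t}$ have the same law.
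\end{proof}

\subsection{Joining Two Blocks}
Let $\eta=\alpha^{-c/2}$. We write $\E^s_{a,b}$ for expectation conditioned on $z(0)=a$ and $z(s)=b$.

\begin{lem}\label{join}
Let $v,\xi$ be unit vectors in the domain of $A^{1/2}$, let $a,b\in\R^d$, and let $\varphi$ be a bounded probability density on $[2\eta,5\eta]$. Put $\Lambda=\alpha+16N(v)+16N(\xi)$ and $R=1+|a|+|b|$. Then
$$\int\varphi(s)\,\E^s_{a,b}\log|\ip{J_{0,s}v}{\xi}|\,ds\ge-C\Lambda^{1-c/4}R^2\log(2+\eta\|\varphi\|_\infty).$$
\end{lem}

\begin{proof}
\emph{Step 1: a deterministic path.} Let $r=c_0/(\Lambda R)$, where $c_0$ is a small constant. Let $J_-$ and $J_+$ be the solution operators along the affine paths of duration $r$ from $a$ to $0$ and from $0$ to $b$. By the choice of $\Lambda$, both $\|P_\Lambda v\|$ and $\|P_\Lambda\xi\|$ are at least $3/4$. Thus \eqref{eq:dyson} gives $\|P_\Lambda J_-v\|\ge1/2$ and $\|P_\Lambda J_+^*\xi\|\ge1/2$.

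By Assumption \ref{as2}(ii), there are controls $h_1,h_2$ such that $v'=J^{h_1}J_-v$ and $\xi'=(J_+J^{h_2})^*\xi$ satisfy
\begin{equation}\label{eq:ends}
|\ip{v'}{e^*}\ip{e}{\xi'}|\ge\exp(-C\Lambda^{1-c}).
\end{equation}
The four pieces have total duration $\ell\le\eta$. For $s\in[2\eta,5\eta]$, let $\gamma_s$ be the path that runs through the first affine piece, then $h_1$, then stays at $0$ for time $s-\ell$, then runs through $h_2$ and the second affine piece. We have
$$\ip{J^{\gamma_s}v}{\xi}=\Psi(s):=\ip{e^{(s-\ell)L_\alpha}v'}{\xi'}.$$

\emph{Step 2: most durations are good.} Apply Assumption \ref{as2}(i) with $2\eta$ in place of $\eta$. Together with \eqref{eq:ends}, it gives $s_*\in[2\eta,5\eta]$ with
$$\log|\Psi(s_*)|\ge-C\Lambda^{1-c}-C\eta^{-2}\ge-C\Lambda^{1-c/2}.$$
For $\Re t>0$ we have $\|e^{-tA}\|\le1$, and hence $\|e^{tL_\alpha}\|\le e^{C\alpha|t|}$. So $\Psi$ is holomorphic on the rectangle $(\eta,6\eta)+i(-\eta,\eta)$, and $\log|\Psi|\le C\alpha\eta R$ there. Note that $\alpha\eta\le\Lambda^{1-c/2}$. For any fixed, sufficiently large $C_2$, Lemma \ref{pot} rescaled by $\eta$ gives
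\begin{equation}\label{eq:most}
\int\varphi(s)\big(C_2\alpha\eta R-\log|\Psi(s)|\big)ds\le C\Lambda^{1-c/2}R\log(2+\eta\|\varphi\|_\infty).
\end{equation}

\emph{Step 3: from the path to the bridge.} Fix $s$ and write the bridge as $m+Y$. The coordinates of its mean solve $m_i''=\gamma_i^2(m_i-\bar z_i)$, so $|m|\le CR$ and $|m'|\le CR/\eta$. Apply Theorem \ref{gauss} to $f(y)=\ip{J^{m+y}v}{\xi}$ and $h=\gamma_s-m$. Here
$$M=C\alpha\eta R,\quad\beta=C\alpha\sqrt\eta,\quad\rho+\|h\|\le C\sqrt\eta R,\quad H\le C(\Lambda R)^2.$$
We obtain
$$\E^s_{a,b}\log|\ip{J_{0,s}v}{\xi}|\ge-C\log(\Lambda R)\big(C_2\alpha\eta R-\log|\Psi(s)|\big).$$
The lemma follows from \eqref{eq:most} and $\log(\Lambda R)\le C\Lambda^{c/4}R$.
\end{proof}

\begin{cor}\label{super}
For all $t,t'>0$,
$$D(t+t')\le D(t)+D(t')+C\alpha^{-c/4}\big(\alpha+n(t)+n^*(t')\big).$$
\end{cor}

\begin{proof}
We may assume that the right-hand side is finite. Let $S$ be uniform on $[2\eta,5\eta]$ and independent of $z$. Put
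$$J'=J_{t+S,\,t+S+t'},\quad v=v(J_{0,t}),\quad\xi=\xi(J'),\quad a=z(t),\quad b=z(t+S).$$
Then
\begin{equation}\label{eq:prod}
\|J_{0,t+S+t'}\|\ge\|J'\|\,\|J_{0,t}\|\,|\ip{J_{t,t+S}v}{\xi}|.
\end{equation}
Let $p_s$ be the transition density of $z$. Given $(a,b,v,\xi)$, the Markov property shows that $S$ has a density $\varphi(s)$ proportional to $p_s(a,b)$. Given $S$ as well, the path on $[t,t+S]$ is the bridge from $a$ to $b$.

Put $\Xi=R^2+|a-b|^2/\eta$. All its moments are bounded uniformly in $\eta$. The Gaussian formula for $p_s$ gives $|\log(\eta^{d/2}p_s(a,b))|\le C\Xi$ for $s\in[2\eta,5\eta]$, so $\log(2+\eta\|\varphi\|_\infty)\le C\Xi$. By Lemma \ref{join} and H\"older's inequality,
$$\E\log|\ip{J_{t,t+S}v}{\xi}|\ge-C(\E\Lambda)^{1-c/4}\ge-C\alpha^{-c/4}\E\Lambda.$$
Now take logarithms and expectations in \eqref{eq:prod}. The claim follows because $D(t+t')\le\E D(t+S+t')$ and $\alpha\E S\le5\alpha^{1-c/4}$.
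\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
By \eqref{eq:king} and Lemma \ref{block}, $\limsup_\alpha\lambda(\alpha)/\alpha\le\int\sa\,d\mu$.

For the lower bound, fix $\delta\in(0,\frac12)$ and let $\epsilon=C\alpha^{-c/4}$ be the factor in Corollary \ref{super}. By Lemmas \ref{block} and \ref{freq}, there is $t'\in[\delta,\delta+\delta^2]$ with $n^*(t')\le\delta^{-2}D(1)\le C_\delta\alpha$. Since $D$ is nondecreasing,
$$\int_0^T\big(D(t+t')-D(t)\big)dt\ge t'\big(D(T)-D(t')\big).$$
Integrate Corollary \ref{super} over $t\in[0,T]$ and use Lemma \ref{freq}. As $D(T)$ is finite, we obtain
$$(\delta-\epsilon)D(T)\le D(t')+T\big(D(\delta+\delta^2)+C_\delta\epsilon\alpha\big).$$
Take $\alpha$ so large that $\epsilon<\delta$. Dividing by $T$ and letting $T\to\infty$ gives
$$(\delta-\epsilon)\big(C_0\alpha-\lambda(\alpha)\big)\le D(\delta+\delta^2)+C_\delta\epsilon\alpha.$$
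In particular $\lambda(\alpha)$ is finite. Divide by $\alpha\delta$, let $\alpha\to\infty$, and then let $\delta\to0$. By Lemma \ref{block},
$$C_0-\liminf_{\alpha\to\infty}\frac{\lambda(\alpha)}\alpha\le C_0-\int\sa\,d\mu,$$
which is the lower bound.
\end{proof}

\section{Some Important Classes of Equations}\label{sec:classes}

\subsection{Dissipation with Simple Spectrum}
Suppose that $B_0=C_\alpha=0$, and that $A$ has orthonormal eigenvectors $\psi_n$ with eigenvalues satisfying
\begin{equation}\label{eq:gap}
n^2/C\le\kappa_n\le Cn^2,\qquad\kappa_{n+1}-\kappa_n\ge1/C.
\end{equation}
Fix $i\in\{1,\dots,d\}$. The \emph{weight} of a sequence of indices $n_0,\dots,n_r$ is $\prod_{l=1}^r\ip{B_i\psi_{n_{l-1}}}{\psi_{n_l}}$. We say there is a \emph{$\Lambda$-link} from $n$ to $m$ if, for some $r\le C\sqrt\Lambda$:
\begin{itemize}
\item exactly one sequence of $r$ steps from $n$ to $m$ has nonzero weight;
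\item this weight has modulus at least $\Lambda^{-Cr}$, and $\kappa_{n_l}\le\Lambda$ along the sequence.
\end{itemize}

\begin{lem}\label{crit}
Suppose that for all large $\Lambda$ and every $n$ with $\kappa_n\le\Lambda$, one can go from $n$ to $1$, and from $1$ to $n$, by at most three $\Lambda$-links. Then Assumption \ref{as2} holds with $e=e^*=\psi_1$ and $c=1/4$.
\end{lem}

\begin{proof}
Part (i) is Lemma \ref{muntz}.

For (ii), take $\phi\ge0$ in $H^1_0(0,1/\Lambda)$ with $\|\phi'\|_{L^2}\le1/3$ and $\int\phi\ge\Lambda^{-2}$. Use $\zeta\phi$ as the $i$-th coordinate of a control. If there is a link of $r$ steps from $n$ to $m$, the coefficient of $\zeta^r$ in $\ip{J^{\zeta\phi}\psi_n}{\psi_m}$ has modulus at least $e^{-1}\Lambda^{-Cr}(\int\phi)^r/r!$. By Cauchy's estimate, for some $|\zeta|=1$ the control $h=\zeta\phi$ satisfies $|\ip{J^h\psi_n}{\psi_m}|\ge\exp(-C\Lambda^{2/3})$.

By \eqref{eq:gap}, the product in Lemma \ref{muntz} is at most $(Cn)^{Cn}$. Take $\eta=\Lambda^{-1/3}$. Whenever $\kappa_n\le\Lambda$, the function $q_n$ given by that lemma has $\|q_n\|_{L^1}\le\exp(C\Lambda^{2/3})$.

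Given $v$, pick $n$ with $\kappa_n\le\Lambda$ and $|\ip{v}{\psi_n}|\ge\Lambda^{-1}\|P_\Lambda v\|$. If $n=1$, use the zero control of duration $1/\Lambda$. Otherwise let $n=m_0,\dots,m_p=1$ be joined by $p\le3$ links, with controls $h_1,\dots,h_p$. Integrating
$$\ip{J^{h_p}e^{-t_pA}\cdots J^{h_1}e^{-t_1A}v}{\psi_1}$$
against $\prod_lq_{m_{l-1}}(t_l)$ gives $\ip{v}{\psi_n}\prod_l\ip{J^{h_l}\psi_{m_{l-1}}}{\psi_{m_l}}$. Hence, for some $t_l\in(\eta,2\eta)$, the displayed quantity has modulus at least $\exp(-C\Lambda^{2/3})\|P_\Lambda v\|$. The concatenated control has duration at most $\Lambda^{-1/4}$. The same argument for the adjoint gives the second control.
\end{proof}

\subsection{Equations with a Quadratic Nonlinearity}
The next lemma is a special case of the random unstable manifold theorem \cite{LL10}. Consider, on a real Hilbert space,
\begin{equation}\label{eq:nonlin}
v'=-Av+\mathcal B(z(t))v+\mathcal N(v,v).
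\end{equation}
Here $A>0$ is self-adjoint with compact inverse, $\mathcal B$ is affine in $z$, $\mathcal N$ is bilinear, and
$$\|\mathcal B(z)v\|\le C(1+|z|)\|A^{1/2}v\|,\qquad\|A^{-1/4}\mathcal N(v,w)\|\le C\|A^{1/2}v\|\,\|A^{1/2}w\|.$$

\begin{lem}\label{unstable}
Suppose that the linear part of \eqref{eq:nonlin} has top exponent $\lambda>0$. Then almost surely it has a solution $\phi$ on $(-\infty,0]$ with $\phi(0)\neq0$, and for all small $a$ equation \eqref{eq:nonlin} has a solution $v_a$ on $(-\infty,0]$, such that
$$\|A^{1/2}\phi(t)\|\le Ce^{3\lambda t/4},\qquad\|A^{1/2}(v_a-a\phi)(t)\|\le Ca^2e^{\lambda t}.$$
The constant $C$ is random.
\end{lem}

\begin{proof}
Let $J_{s,t}$ be the linear solution operator. For $0<t-s\le1$, the singular Gronwall inequality bounds $\|J_{s,t}\|$ and $(t-s)^{3/4}\|A^{1/2}J_{s,t}A^{1/4}\|$ by $C\exp(C\sup_{[s,t]}|z|^2)$. Cut $(-\infty,0]$ into long blocks of equal length and apply Birkhoff's theorem to the logarithms of the block norms. Almost surely,
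$$\|A^{1/2}J_{s,t}A^{1/4}\|\le C\big(1+(t-s)^{-3/4}\big)e^{\lambda(t-s)+\lambda|s|/8},\qquad s<t\le0.$$
The cocycle is compact, and it is injective by backward uniqueness. The multiplicative ergodic theorem \cite{LL10} therefore gives a nonzero solution $\phi$ with $t^{-1}\log\|\phi(t)\|\to\lambda$ as $t\to-\infty$. Smoothing gives the stated bound on $\phi$. For small $a$, the map
$$v\mapsto a\phi(t)+\int_{-\infty}^tJ_{s,t}\mathcal N(v(s),v(s))\,ds$$
is a contraction on a ball of radius $C|a|$ for the norm $\sup_{t\le0}e^{-3\lambda t/4}\|A^{1/2}v(t)\|$. On this ball the integral is $O(a^2e^{11\lambda t/8})$.
\end{proof}

We call a laminar solution \emph{nonlinearly unstable} if, almost surely, some solution on $(-\infty,0]$ approaches it exponentially as $t\to-\infty$ and is not horizontally uniform at time $0$.

In Sections \ref{sec:ben} and \ref{sec:chan}, the deviation from the laminar solution satisfies \eqref{eq:nonlin} in $L^2$. The bound on $\mathcal N$ holds because the domain of $A^{1/4}$ embeds in $L^4$. The horizontal average of $\phi$ solves a heat equation and tends to zero as $t\to-\infty$, so it vanishes. Thus in both examples a positive exponent implies nonlinear instability.

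\section{Examples}\label{sec:ex}

\subsection{Rayleigh--B\'enard Convection}\label{sec:ben}
Let $\Pra,\Ra>0$. In the layer $0<y<\pi$, periodic in $x$ with any period, consider
\begin{align*}
\partial_tu+u\cdot\nabla u+\nabla p&=\Pra(\Delta u+T\mathbf e_y),\qquad\nabla\cdot u=0,\\
dT+u\cdot\nabla T\,dt&=(\Delta T+\Ra\,u^y)\,dt+\sigma\sin(2y)\,dW.
\end{align*}
The plates are isothermal and stress-free, so $T=u^y=\partial_yu^x=0$ at $y=0,\pi$. We take $u^x$ to have mean zero. The conductive state is $u=0$, $T=\sigma z(t)\sin2y$, where $dz=-4z\,dt+dW$. The deviation $\theta=T-\sigma z\sin2y$ satisfies
$$\partial_t\theta+u\cdot\nabla\theta=\Delta\theta+(\Ra-2\sigma z\cos2y)u^y.$$
Let $\lambda(\sigma)$ be the top Lyapunov exponent in $L^2$ of the linearization at $(u,\theta)=0$.

\begin{thm}\label{benard}
For all $\Pra,\Ra>0$,
$$\lim_{\sigma\to\infty}\frac{\lambda(\sigma)}{\sqrt\sigma}=\Gamma(3/4)\sqrt{\Pra/\pi}.$$
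In particular, the conductive state is nonlinearly unstable for large $\sigma$. If $\Ra<27/4$ and $\sigma$ is small, then every solution converges to the conductive state exponentially, almost surely.
\end{thm}

\begin{proof}
Since $z$ has variance $1/8$, the claimed limit equals $\sqrt{2\Pra}\,\E|z|^{1/2}$.

\emph{Step 1: weak noise.} Put $\mathcal E=\|u\|^2/\Pra+\|\theta\|^2/\Ra$ and $\mathcal G=\|\nabla u\|^2+\|\nabla\theta\|^2/\Ra$. The inequality $k^2/(k^2+n^2)^3\le4/27$ for $n\ge1$ gives $2\ip{\theta}{u^y}\le(4\Ra/27)^{1/2}\mathcal G$. Hence
$$\tfrac12\mathcal E'\le-\big(1-(4\Ra/27)^{1/2}\big)\mathcal G+C\sigma|z|\mathcal E.$$
The last assertion follows from the Poincar\'e inequality and the ergodic theorem.

\emph{Step 2: the upper bound.} For a constant $\varrho>0$, the norm $(\|u\|^2+\varrho^2\|\theta\|^2)^{1/2}$ grows at rate at most $\frac12\big(\Pra/\varrho+\varrho(\Ra+2\sigma|z|)\big)$. On $[0,\delta]$ take $\varrho^2=\Pra/(2\sigma|z(0)|)$. The change of norm costs $\E|\log\varrho|=O(\log\sigma)$. By subadditivity,
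$$\limsup_{\sigma\to\infty}\frac{\lambda(\sigma)}{\sqrt\sigma}\le\frac{\sqrt{2\Pra}}{2\delta}\int_0^\delta\E\Big[|z(0)|^{1/2}+\frac{|z(t)|}{|z(0)|^{1/2}}\Big]dt.$$
Since $|z(0)|^{-1/2}\in L^{3/2}$, the right-hand side tends to $\sqrt{2\Pra}\,\E|z|^{1/2}$ as $\delta\to0$.

\emph{Step 3: one Fourier sector.} Fix a large horizontal wave number $k$ and put $\alpha=\sqrt\sigma$. For odd $n\ge1$ set $\kappa_n=k^2+n^2$ and $b_n=k/\sqrt{\kappa_n}$. The fields
$$u=\sum_{n\text{ odd}}\frac{u_n}{\sqrt{\kappa_n}}(in\cos ny,\,k\sin ny)e^{ikx},\qquad\theta=\alpha\sum_{n\text{ odd}}\vartheta_n\sin(ny)e^{ikx}$$
form an invariant subspace for the linearization. On it,
\begin{align*}
u_n'&=-\Pra\,\kappa_nu_n+\alpha\Pra\,b_n\vartheta_n,\\
\vartheta_n'&=-\kappa_n\vartheta_n+\alpha^{-1}\Ra\,b_nu_n-\alpha z\,(\mathsf Mbu)_n.
\end{align*}
Here $b=\operatorname{diag}(b_n)$, and $\mathsf M$ is multiplication by $2\cos2y$. Its nonzero entries are $\mathsf M_{11}=-1$ and $\mathsf M_{n,n\pm2}=1$. This is \eqref{eq:lin} with
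$$B_0(u,\vartheta)=(\Pra\,b\vartheta,0),\qquad B_1(u,\vartheta)=(0,-\mathsf Mbu),$$
and both operators are compact.

The nonzero eigenvalues of $B(z)$ are the square roots of those of $-z\Pra\,b\mathsf Mb$. As $k\to\infty$, $b$ tends strongly to the identity, and $\mathsf M$ has spectrum $[-2,2]$. So the largest eigenvalues of $b\mathsf Mb$ and $-b\mathsf Mb$ both tend to $2$. Thus Assumption \ref{as1}(a) holds for large $k$, and $\int\sa\,d\mu\to\sqrt{2\Pra}\,\E|z|^{1/2}$ as $k\to\infty$. By Theorem \ref{main}, it remains to verify Assumption \ref{as2} for each fixed large $k$.

\emph{Step 4: Assumption \ref{as2}(i).} The operator $L=L_\alpha$ is a direct sum of $2\times2$ blocks $L^{(n)}$. One diagonal matrix, with condition number $O(\alpha)$, conjugates all of them to symmetric matrices independent of $\alpha$. Their eigenvalues are
$$\omega_n^\pm=-\tfrac12(1+\Pra)\kappa_n\pm\big(\tfrac14(\Pra-1)^2\kappa_n^2+\Pra\,\Ra\,b_n^2\big)^{1/2}.$$
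The sequence $\omega_n^+$ is strictly decreasing, so $\omega=\omega_1^+$ is a simple eigenvalue of $L$. Let $e$ and $e^*$ be corresponding unit eigenvectors of $L$ and $L^*$. Then (i) follows from Lemma \ref{muntz}, after shifting all eigenvalues by a constant.

We will also use that the four numbers $\omega_1^\pm,\omega_3^\pm$ are distinct for large $k$. If $\Pra\ne1$, they equal $-\kappa_n+O(k^{-2})$ and $-\Pra\,\kappa_n+O(k^{-2})$ for $n=1,3$. If $\Pra=1$, a coincidence requires $8=\sqrt{\Ra}\,(b_1\pm b_3)$. This fails for large $k$, because $b_1-b_3\to0$ and $b_1+b_3$ is strictly increasing in $k$.

\emph{Step 5: Assumption \ref{as2}(ii).} Let $Q_m$ be the projection on the blocks $n\le m$. Choose an odd $m_0$ with $3\le m_0\le C\sqrt\Lambda$ and $P_\Lambda\le Q_{m_0}$. On these blocks $\|L\|\le C\Lambda$. Put $\tau=\Lambda^{-2}$ and $K_t=e^{(\tau-t)L}B_1e^{tL}$ for $0\le t\le\tau$. We claim that there is $C_1$ such that, for all $v$ and all odd $m\le m_0-2$,
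\begin{align}
\|Q_{m+2}v\|&\le\Lambda^{C_1}\big(\|Q_me^{\tau L}v\|+\max_t\|Q_mK_tv\|\big),\label{eq:obs1}\\
\|Q_3v\|&\le\Lambda^{C_1}\max_t|\ip{K_tv}{e^*}|.\label{eq:obs2}
\end{align}
Write $u_n(t)$ for the velocity coordinates of $e^{tL}v$.

In \eqref{eq:obs1}, the first term on the right controls $Q_mv$. The second then controls $b_{m+2}u_{m+2}(t)$ for all $t\in[0,\tau]$. The values at $t=0$ and $t=\tau$ determine the block $m+2$ of $v$ with polynomial loss, because the upper right entry of $e^{\tau L^{(n)}}$ is at least $\tau\alpha b_n/C$.

For \eqref{eq:obs2}, note that $\ip{K_tv}{e^*}$ equals $e^{(\tau-t)\omega}\big(b_1u_1(t)-b_3u_3(t)\big)$ times the conjugate of the temperature coordinate of $e^*$. Both coordinates of every unit eigenvector of $L^{(1)}$, $L^{(3)}$ and their adjoints have modulus at least $1/(C\alpha)$. The function $b_1u_1-b_3u_3$ is a combination of four exponentials with distinct exponents independent of $\alpha$. Its maximum modulus on $[0,\tau]$ is therefore at least $\tau^3/C$ times its largest coefficient. This proves \eqref{eq:obs2}.

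Given $v$ and $m$, let $t$ attain the maximum in \eqref{eq:obs1}, and put $w=\Lambda^{-C_1-2}$. Let $\phi\ge0$ be a tent function on an interval of length $w$ in $[0,\tau]$ containing $t$, with $\int\phi=w^2$. Then $\|\phi'\|_{L^2}^2\le Cw$. The first two Taylor coefficients of $\zeta\mapsto J^{\zeta\phi}$ are $e^{\tau L}$ and $\alpha\int\phi(t')K_{t'}\,dt'$. Moreover, $Q_mK_{t'}=Q_mK_{t'}Q_{m+2}$, and this operator is $C\Lambda$-Lipschitz in $t'$. By \eqref{eq:obs1} and Cauchy's estimates, there is $|\zeta|=1$ with
$$\|Q_mJ^{\zeta\phi}v\|\ge\Lambda^{-C}\|Q_{m+2}v\|.$$
In the same way, \eqref{eq:obs2} gives a pulse with $|\ip{J^{\zeta\phi}v}{e^*}|\ge\Lambda^{-C}\|Q_3v\|$.

Apply these estimates in turn to the current state, starting from $Q_{m_0}$. The concatenation of the at most $m_0$ pulses is a control $h_1$ of duration at most $C\Lambda^{-3/2}$, and
$$|\ip{J^{h_1}v}{e^*}|\ge\Lambda^{-C\sqrt\Lambda}\|P_\Lambda v\|.$$
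Since $B_1^*(u,\vartheta)=(-b\mathsf M\vartheta,0)$, the adjoint system has the same structure with $u$ and $\vartheta$ exchanged, and this gives $h_2$. Thus (ii) holds with $c=1/4$.
\end{proof}

\subsection{Channel Flow with No-Slip Walls}\label{sec:chan}
Let $\mathcal J$ be a finite set of positive integers that contains an even number. Let $f_j\in\R$ and $\sigma_j>0$ for $j\in\mathcal J$. On $(\R/2\pi\Z)\times(0,\pi)$, with $\nabla\cdot u=0$ and $u=0$ on the walls, consider
$$du+(u\cdot\nabla u+\nabla p)\,dt=\nu\Delta u\,dt+\mathbf e_x\sum_{j\in\mathcal J}\sin(jy)\big(\nu f_j\,dt+\sqrt\nu\,\sigma_j\,dW_j\big).$$
The laminar solution is $U(t,y)\mathbf e_x$ with $U=\sum_jz_j(\nu t)\sin jy$, where $z_j$ is an Ornstein--Uhlenbeck process with rate $j^2$, mean $f_j/j^2$ and noise strength $\sigma_j$. The law of $U(t,\cdot)$ does not depend on $\nu$.

For $k\ge1$, let $\lambda_k(\nu)$ be the top exponent of the linearization at horizontal wave number $k$. Let $\sa_k(U)\ge0$ be the growth rate of Rayleigh's equation, that is, the largest real part of the spectrum of the operator $B_U$ below.

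\begin{thm}\label{channel}
For every $k\ge1$, $\lambda_k(\nu)\to\E\,\sa_k(U)$ as $\nu\to0$. The limit is positive for $k=1$, so the laminar solution is nonlinearly unstable for all small $\nu$.
\end{thm}

For example, take $\mathcal J=\{1,2\}$, $f_1=1$ and $f_2=0$. The mean flow $\sin y$ is concave and has no inviscid instability, and $\sigma_1,\sigma_2$ may be arbitrarily small.

\begin{proof}
Put $\DD=k^2-\partial_y^2$. We work with stream functions in $\HH=H^1_0(0,\pi)$, with the energy inner product $\int\psi'\bar\phi'+k^2\psi\bar\phi$. In the time variable $\nu t$, the linearization is \eqref{eq:lin} with $\alpha=1/\nu$ and $B_0=C_\alpha=0$. Here $A$ is the Stokes operator, given by the form $\int|\DD\psi|^2$ on $H^2_0$. With $\DD^{-1}$ the Dirichlet inverse, $B(z)=B_U$ and its adjoint are
$$B_U\psi=-ik\DD^{-1}(U\DD\psi+U''\psi),\qquad B_U^*\psi=ik\big(U\psi+\DD^{-1}(U''\psi)\big).$$
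Thus $2(\Re B_U)\psi=-ik\DD^{-1}(2U'\psi'+U''\psi)$. This maps $H^1$ to $H^2$, so it is Hilbert--Schmidt on $\HH$. Complex conjugation turns $B_U$ into $-B_U$. Hence Assumption \ref{as1}(b) holds.

Let $r=y-\pi/2$. The eigenvalues of $A$ are $\kappa_n=k^2+\omega_n^2$. The eigenfunctions are proportional to
\begin{align*}
\frac{\cos\omega_nr}{\cos(\omega_n\pi/2)}-\frac{\cosh kr}{\cosh(k\pi/2)},&\qquad\omega_n\tan\frac{\omega_n\pi}2=-k\tanh\frac{k\pi}2\quad(n\text{ odd}),\\
\frac{\sin\omega_nr}{\sin(\omega_n\pi/2)}-\frac{\sinh kr}{\sinh(k\pi/2)},&\qquad\omega_n\cot\frac{\omega_n\pi}2=k\coth\frac{k\pi}2\quad(n\text{ even}).
\end{align*}
Here $\omega_n\in(n,n+1)$ and $\omega_n=n+1-O(1/n)$, so \eqref{eq:gap} holds. The displayed functions have norm $O(n)$ in $\HH$.

Fix an even $j\in\mathcal J$ and let $B=B_{\sin jy}$. This operator reverses parity in $r$. We claim that for each $m$ there is $C_m$ such that
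\begin{equation}\label{eq:link}
\min\big(|\ip{B\psi_m}{\psi_n}|,|\ip{B^*\psi_m}{\psi_n}|\big)\ge n^{-C_m}\quad\text{for all large $n$ with $n-m$ odd}.
\end{equation}
Let $g$ be $B\psi_m$ or $B^*\psi_m$. It is an exponential polynomial. Compute $\ip{g}{\psi_n}=\int g\,\DD\psi_n$ explicitly and use the equation for $\omega_n$. Up to the normalization of $\psi_n$, the result is a fixed rational function of $\omega_n$ for all large $n$ of the given parity. So \eqref{eq:link} holds unless this rational function vanishes identically.

If it does, then $g$ is a finite combination of eigenfunctions, and $\DD g$ contains only purely imaginary exponents. However, $\DD g$ equals
$$-ik\sin(jy)(\DD-j^2)\psi_m\qquad\text{or}\qquad ik(\DD-j^2)(\sin(jy)\psi_m).$$
Both contain $e^{(k+ij)r}$ with a nonzero coefficient, because $\DD-j^2$ multiplies $e^{kr}$ by $-j^2$ and $e^{(k+ij)r}$ by $-2ijk$. This proves \eqref{eq:link}.

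Hence every large even $n$ is linked to $1$ in both directions, by links of one step. Every large odd $n$ is linked to one fixed large even index. Each of the finitely many remaining indices is linked to some fixed large index. So Lemma \ref{crit} and Theorem \ref{main} give the limit.

Finally, we use a theorem of Lin \cite{Lin03}. Let $U_s$ be an inflection value of $U$, and suppose that $V=-U''/(U-U_s)$ is smooth and positive. If the lowest Dirichlet eigenvalue of $-\partial_y^2-V$ is $-k_*^2<0$, then $\sa_k(U)>0$ for $0<k<k_*$. For $U=\sin jy$ we have $k_*^2=j^2-1\ge3$. The unstable eigenvalue at $k=1$ is isolated, so $\sa_1>0$ on an open set of $z$. Since $\mu$ has full support, $\E\,\sa_1(U)>0$.
\end{proof}

\subsection{Kolmogorov Flow}
Let $p\in\Z^2$ with $|p|>1$, and let $\sigma>0$. On $(\R/2\pi\Z)^2$, consider the equation for the mean-zero vorticity
$$dw+u\cdot\nabla w\,dt=\nu\Delta w\,dt+\sigma\sin(p\cdot x)\,dW.$$
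Following \cite{LLS26}, linearize about the stationary solution proportional to $\sin(p\cdot x)$, and project away from the Fourier modes with $|l|=|p|$. Let $\lambda_\nu$ be the top exponent. Let $\sa_p$ be the largest real part of an eigenvalue of the Euler equations linearized at $w=\sin(p\cdot x)$. It is known that $\sa_p>0$, see \cite[Theorem 3.1]{LLS26}.

\begin{thm}\label{kolm}
$\displaystyle\lim_{\nu\to0}\sqrt\nu\,\lambda_\nu=\frac{\sigma\,\sa_p}{|p|\sqrt\pi}$.
\end{thm}

\begin{proof}
In the time variable $\nu t$, the linearization is $v'=\Delta v+\alpha zBv$, with $\alpha=\nu^{-3/2}$ and $dz=-|p|^2z\,dt+\sigma\,dW$. Thus $\sqrt\nu\lambda_\nu=\lambda(\alpha)/\alpha$ and $\E|z|=\sigma/(|p|\sqrt\pi)$. Up to a global sign,
$$Be^{il\cdot x}=\frac{i\,p^\perp\cdot l}{2|p|^2}\,r_l\big(e^{i(l+p)\cdot x}+e^{i(l-p)\cdot x}\big),\qquad r_l=1-\frac{|p|^2}{|l|^2},$$
where terms on the circle $|l|=|p|$ are dropped. Off this circle, $|r_l|$ is bounded above and below.

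The space splits orthogonally into the maximal runs of consecutive points of the chains $l+\Z p$ that avoid the circle. On chains parallel to $p$ we have $B=0$. On runs where $r_l$ has constant sign, $B$ conserves $\sum|r_l||v_l|^2$. Together these parts have exponent at most $0$ and carry no unstable eigenvalue.

Finitely many runs remain, and each is infinite. If $|l|$ is not injective on such a run, then the run is a whole chain, and its reflection commutes with $\Delta$ and $B$. In that case we split it into its even and odd parts. This leaves finitely many pieces. On each of them $-\Delta$ has distinct integer eigenvalues satisfying \eqref{eq:gap}. In the order of the chain, $B$ is tridiagonal with off-diagonal entries bounded away from zero. So the direct path between any index and the lowest one is a link, and Lemma \ref{crit} applies.

The entries of $B$ are purely imaginary, and the differences $r_{l+p}-r_l$ are square summable along a chain. Hence Assumption \ref{as1}(b) holds. By Theorem \ref{main}, the rescaled exponent of each piece tends to $\E|z|$ times the growth rate of $B$ on that piece. Taking the maximum over the pieces proves the theorem.
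\end{proof}

\end{document}
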